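# The orbit method for quantized moduli spaces of $G$-local systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply-connected semisimple group, $\Sigma$ a triangulable marked surface, and $q$ not a root of unity. We determine all prime ideals of the quantized function ring (the stated skein algebra) of the moduli space of $G$-local systems on $\Sigma$, together with all inclusions among them. The prime spectrum is homeomorphic to the Poisson prime spectrum of the moduli space, and the primitive spectrum is homeomorphic to its space of symplectic leaves. The proof rests on a local structure theorem for the Wilson lines around the marked points. We also treat punctured surfaces, where each puncture contributes the ideals of one copy of the quantum group.

**Contents.** 1. Introduction. 2. The ring $\mathcal O_q(G/U^+)$. 3. Corner Wilson lines on $Y_\Sigma$. 4. Comparison of quantum and Poisson spectra. 5. Punctured surfaces. 6. Examples.

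## 1. Introduction

Let $G$ be a simply-connected semisimple complex algebraic group with maximal torus $H$ and Weyl group $W$. Let $\Sigma$ be a surface with marked points on its boundary, and $\mathbb B$ its set of boundary intervals. The $G$-local systems on $\Sigma$, trivialized at one point of each boundary interval, form a smooth affine variety $Y_\Sigma$. It carries the Fock–Rosly Poisson structure [FR] and an action of $\mathbf H=H^{\mathbb B}$. Its quantization $\mathcal O_q(Y_\Sigma)$ is known as the quantum moduli (or graph) algebra [AGS, BR], and as the stated or internal skein algebra [Le, BBJ, BFR].

A basic problem about such an algebra is to find its primitive ideals, the annihilators of its irreducible representations. The orbit method predicts that they correspond to symplectic leaves. In the strong form conjectured by Goodearl for quantized coordinate rings [Go10, Conjecture 9.1], the correspondence is a homeomorphism, so that inclusions of ideals match closure relations of leaves. The study of the spectra of moduli algebras was proposed in [BFR].

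In this paper we solve this problem. Our starting point is the work of Ishibashi, Oya and Shen [IOS]. They cut out the Fock–Goncharov space $\mathcal A^\times_{G,\Sigma}$ by conditions on the Wilson lines around the marked points, and use Wilson lines to identify its function ring with a cluster algebra. We show that these *corner Wilson lines* control all prime ideals of the quantization.

**Theorem 1.** *Let $\Sigma$ be a connected triangulable marked surface without punctures, and let $q\in\mathbb C^\times$ not be a root of unity. There is an $\mathbf H$-equivariant homeomorphism*
$$\operatorname{Spec}\mathcal O_q(Y_\Sigma)\;\cong\;\operatorname{PSpec}\mathcal O(Y_\Sigma)$$
*onto the space of prime Poisson ideals. It restricts to a homeomorphism from $\operatorname{Prim}\mathcal O_q(Y_\Sigma)$ onto the space of symplectic leaves of $Y_\Sigma$, with the quotient of the Zariski topology.*

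The spectrum is computed explicitly in Theorem 4.5. It is a union of spectra of Laurent polynomial rings indexed by $W^{\mathbb B}$, glued by a rule read off from the Bruhat order. It depends only on the number of marked points on each boundary component, and not on the genus. The closed stratum is $\mathcal A^\times_{G,\Sigma}$, and we obtain all two-sided ideals of its quantization (Corollary 6.1).

We prove Theorem 1 in Section 4, in three steps.

1. By encircling skeins with a Wilson line, we show that the open stratum has no nontrivial $\mathbf H$-stable ideals (Proposition 3.3).
2. Near any stratum, the algebra factors into the algebra of that stratum and a quantum Schubert cell generated by corner Wilson lines (Proposition 4.1). This transfers step 1 to all strata.
3. The inclusions between strata are then computed inside the Schubert cell, using the dual canonical basis.

The closest earlier results are the following.

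- For $\mathcal O_q(G)$, the primitive ideals were classified by Hodges–Levasseur [HL] and Joseph [Jos], and Yakimov [Yak] gave an equivariant bijection with the leaves. Fryer [Fry] proved the homeomorphism for $SL_3$; see also the survey [Go22]. This algebra belongs to the bigon, which is not triangulable and is not considered here.
- Goodearl–Letzter [GL] developed torus stratifications in general, and Brown–Goodearl [BG15] formulated the problem of gluing the strata. Our Lemma 4.2 adapts an argument of Joseph.
- Baseilhac–Faitg–Roche [BFR] proved that the algebras with one marked point are noetherian domains over $\mathbb C(q^{1/D})$. Ishibashi–Oya [IO] studied quantum Wilson lines and cluster structures for disks.
- Li-Bland–Ševera [LS] construct symplectic subspaces of $Y_\Sigma$ by conditions on boundary holonomies.
- Step 2 is a quantum Kazhdan–Lusztig lemma. For flag varieties its Poisson form is due to Lu–Yu [LY], and our induction resembles that of [BS]. The multiplicativity of the basis used in step 3 is essentially due to Kimura [Kim].

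We next add punctures. Let $U^{\rm ev}\subset U_q(\mathfrak g)$ be the subalgebra generated by $E_s$, $F_sK_{\alpha_s}$ and the $K_{2\mu}$ for all weights $\mu$.

**Theorem 2.** *Let $\Sigma$ and $q$ be as in Theorem 1, and let $\Sigma_n$ be obtained from $\Sigma$ by removing $n$ interior points. There is an $\mathbf H$-equivariant homeomorphism*
$$\operatorname{Spec}\mathcal O_q(Y_{\Sigma_n})\;\cong\;\operatorname{Spec}\big(\mathcal O_q(Y_\Sigma)\otimes (U^{\rm ev})^{\otimes n}\big),$$
*and the right side is described by Theorem 4.5. The locally closed primes correspond to pairs consisting of a symplectic leaf of $Y_\Sigma$ and a locally closed prime of $(U^{\rm ev})^{\otimes n}$, ordered componentwise.*

We prove Theorem 2 in Section 5, using Alekseev's decoupling map [Ale]. It covers the graph algebras $\mathcal L_{g,n}$ of [AGS, BR] for all $g\ge1$ and $n\geq 0$. Remark 5.3 compares locally closed and primitive ideals. Surfaces with no marked boundary are not treated.

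## 2. The ring $\mathcal O_q(G/U^+)$

### 2.1. Notations from quantum groups

Write $q=e^\hbar$ and $q^t=e^{t\hbar}$, so that $q^t\ne1$ for every nonzero rational $t$. Let $X\supset X_+$ be the weight lattice and the set of dominant weights. Put $\lambda^*=-w_0\lambda$, and let $e\in W$ be the identity.

We follow the conventions of [Jan]. The algebra $U=U_q(\mathfrak g)$ is generated by $E_s,F_s$ and $K_\mu$ $(\mu\in X)$, with
$$\Delta E_s=E_s\otimes1+K_{\alpha_s}\otimes E_s,\qquad \Delta F_s=F_s\otimes K_{-\alpha_s}+1\otimes F_s .$$
From now on $U^\pm$, $U^{\ge0}$ and $U^{\le0}$ denote its usual subalgebras. The weight of a vector $x$ is $|x|$. For a subalgebra $U'$, let $U'_+$ be its augmentation ideal, and $M^{U'}$ the set of vectors of a module $M$ killed by $U'_+$. The braiding is
$$c(x\otimes y)=q^{-(|x|,|y|)}\sum_j\Theta_j^-y\otimes\Theta_j^+x, \tag{2.1}$$
where $\Theta=\sum_j\Theta_j^-\otimes\Theta_j^+=1\otimes1-\sum_s(q_s-q_s^{-1})F_s\otimes E_s+\cdots$ is the quasi-$R$-matrix.

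Let $V(\lambda)$ be the simple module with highest weight vector $\xi_\lambda$ and extremal vectors $\xi_{w\lambda}$. The ring $R=R_G=\bigoplus_{\lambda\in X_+}V(\lambda)$ has the $U$-linear product with $\xi_\lambda\xi_\mu=\xi_{\lambda+\mu}$. It is a domain, and for $x\in V(\lambda)$, $y\in V(\mu)$,
$$xy=q^{(\lambda,\mu)-(|x|,|y|)}\sum_j(\Theta_j^-y)(\Theta_j^+x). \tag{2.2}$$

**The case $q=1$.** Sections 2–4 treat the quantum and the classical cases together, the latter only without punctures. For $q=1$ our algebras are commutative, and the Poisson bracket is the coefficient of $\hbar$ in the commutator. In that case:

- "ideal" means Poisson ideal, and "central" means Casimir;
- a relation $ab=q^tba$ means $\{a,b\}=t\,ab$;
- other commutation relations are replaced by their first-order terms in $\hbar$.

We point out the places where the classical argument needs a separate remark.

### 2.2. Schubert ideals and the dual canonical basis

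Let $I_w(\lambda)$ be the largest $U^+$-stable graded subspace of $V(\lambda)$ not containing $\xi_{w\lambda}$. Define $I_w^-(\lambda)$ in the same way using $U^-$. These are the orthogonal complements of $U^-\xi_{w\lambda}$ and $U^+\xi_{w\lambda}$ for the contravariant form. The sums $I_w$ and $I_w^-$ over all $\lambda$ are ideals of $R$. We have $I_e=0$, and $I_w\subset I_v$ if and only if $w\le v$.

The $U^+$-invariants of $V(\lambda)/I_w(\lambda)$ are the multiples of $\xi_{w\lambda}$. By (2.2), $\xi_{w\lambda}$ $q$-commutes with homogeneous elements modulo $I_w$. It is not a zero divisor in $R/I_w$, because right multiplication by it is $U^+$-linear and injective on invariants. The same statements hold for $I_w^-$.

**Proposition 2.1.** *The dual canonical basis $\mathbf B$ of $R$ has the following properties.*

1. *Each $I_w$ and $I^-_w$ is spanned by a subset of $\mathbf B$.*
2. *If $b\in\mathbf B\setminus I_w$, then $b\,\xi_{w\lambda}$ is congruent modulo $I_w$ to an element of $\mathbf B\setminus I_w$.*
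3. *If $b\in\mathbf B\setminus I_w^-$, then $\xi_{w\lambda}b$ is congruent modulo $I_w^-$ to an element of $\mathbf B\setminus I_w^-$.*

*The resulting subsets and maps of index sets are the same for all $q$, including $q=1$.*

*Proof.* It suffices to work over $\mathbb Z[q^{\pm1}]$ and specialize. Part (1) holds because the integral forms of Demazure and opposite Demazure modules are spanned by canonical basis elements [Kas93].

The product of $R$ is the transpose of the embedding $V(\lambda+\mu)\to V(\lambda)\otimes V(\mu)$, which respects integral forms and crystal bases at $q=0$ [Kas91]. So a product of two elements of $\mathbf B$ has coefficients in $\mathbb Z[q]$, and at $q=0$ it is a basis element or zero.

Put $t=(|x|,|y|)-(\lambda,\mu)$ for $x\in V(\lambda)$ and $y\in V(\mu)$. The map $x\otimes y\mapsto q^{-t}\,\overline{\bar y\,\bar x}$ is $U$-linear and agrees with the product on highest weight vectors. Hence $\overline{xy}=q^t\bar y\bar x$. Together with (2.2), this shows that $b\,\xi_{w\lambda}$ is bar-invariant modulo $I_w$. Its coefficients outside $I_w$ are therefore constants, so it is congruent to a basis element or to zero. It is not congruent to zero, since $\xi_{w\lambda}$ is not a zero divisor. This proves (2), and (3) is proved in the same way. ∎

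In particular, $\xi_{w\lambda}\xi_{w\mu}=\xi_{w(\lambda+\mu)}$.

### 2.3. Two coideal subalgebras

Fix $v\in W$, and a reduced word of $w_0$ that begins with a reduced word of $v$. Let $E_\beta,F_\beta$ be the root vectors and $\Phi_v=\{\beta>0\mid v^{-1}\beta<0\}$. Let $U_1$ be the span of the ordered monomials in the $F_\beta K_\beta$ with $\beta\in\Phi_v$. Let $U_2$ be the span of the ordered monomials in the $E_\beta$ with $\beta\notin\Phi_v$.

Both lie in $\mathcal T=T_v(U^+)$, where $T_v$ is Lusztig's automorphism. Comparing PBW bases and characters gives
$$\mathcal T=U_1\otimes U_2=U_2\otimes U_1,\qquad U_1=\mathcal T\cap U^{\le0},\qquad U_2=\mathcal T\cap U^+ .$$
We grade $\mathcal T$ by the *height* $\langle\rho^\vee,v^{-1}|u|\rangle\geq 0$. The vector $\xi_{v\lambda}$ is killed by $\mathcal T_+$.

**Lemma 2.2.** *Let $\{i,i'\}=\{1,2\}$.*

1. *In a module algebra, $u(ab)=(ua)b$ whenever $u\in U_i$ and $b$ is $U_i$-invariant.*
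2. *If $y$ is $U_1$-invariant and $x$ is $U_2$-invariant, then $\Theta(y\otimes x)=y\otimes x$.*
3. *Pair $u\in U_i$ with $x\in V(\lambda)^{U_{i'}}$ by taking the coefficient of $\xi_{v\lambda}$ in $ux$. This pairing is nondegenerate in $x$. In any given height it is perfect for sufficiently dominant $\lambda$.*

*Proof.* The formula for $\Delta\circ T_v$ [Lus, 37.3.2] gives $\Delta\mathcal T\subset U\otimes\mathcal T$. Hence $\Delta U_i\subset U\otimes U_i$, which proves (1).

The element $\Theta$ is an ordered product of power series in the $F_\beta\otimes E_\beta$ with constant term $1$ [Jan, 8.30]. Each factor fixes $y\otimes x$, which proves (2).

The analogue of (3) for $U^+$, $V(\lambda)$ and $\xi_\lambda$ is standard, and $T_v$ transports it to $\mathcal T$, $V(\lambda)$ and $\xi_{v\lambda}$. A vector is $U_{i'}$-invariant exactly when it is orthogonal to $\mathcal T(U_{i'})_+$. Since $\mathcal T=U_i\oplus\mathcal T(U_{i'})_+$, part (3) follows. ∎

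Put $\mathcal N=R^{U_2}$. By (1), $\mathcal N$ and $R^{U_1}$ are subalgebras. By (2) and (2.2), they $q$-commute with each other.

**Lemma 2.3.** *Let $J$ be $R$ or one of the $I_w$, and let $x\in R$ be homogeneous with $(U_2)_+x\subset J$. Then*
$$x\,\xi_{v\lambda}\in\mathcal N+R^{U_1}(J\cap\mathcal N)\quad\text{for some }\lambda .$$

*Proof.* We use induction on the largest height $k$ of an element of $U_2$ that does not kill $x$. If $k=0$, then $x\in\mathcal N$.

Otherwise, let $(u_i)$ be a basis of weight vectors of height $k$ in $U_2$. Then $y_i=u_ix$ lies in $J\cap\mathcal N$. For large $\lambda$, Lemma 2.2(3) provides weight vectors $x_i\in V(\lambda)^{U_1}$ with $u_jx_i=\delta_{ij}\xi_{v\lambda}$. They are killed by all elements of larger height. Choose scalars $\kappa_i$ with $y_i\xi_{v\lambda}=\kappa_i\xi_{v\lambda}y_i$, and put
$$x'=x\,\xi_{v\lambda}-\sum_i\kappa_ix_iy_i .$$
By Lemma 2.2(1), $x'$ is killed by all elements of $U_2$ of height at least $k$, and $(U_2)_+x'\subset J$. The induction hypothesis applies to $x'$. ∎

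## 3. Corner Wilson lines on $Y_\Sigma$

### 3.1. Notations on marked surfaces

Let $\Sigma$ be a compact connected oriented surface, with a nonempty finite set $\mathbb M\subset\partial\Sigma$ that meets every boundary component. *Triangulable* means $-2\chi(\Sigma)+|\mathbb M|>0$. This excludes exactly the disks with one or two marked points. Choose a point $x_E$ in each boundary interval $E\in\mathbb B$, and put
$$Y_{\Sigma_n}=\operatorname{Hom}\big(\Pi_1(\Sigma_n,\{x_E\}),G\big).$$
We call the segment $\{x_E\}\times(0,1)$ the *gate* $E$.

The algebra $A=\mathcal O_q(Y_{\Sigma_n})$ is spanned by ribbon graphs in $\Sigma_n\times(0,1)$, colored by finite-dimensional $U$-modules of type 1, whose free ends are attached to the gates. Each gate carries a *state*, which is a vector in the tensor product of the colors of its ends, read from top to bottom. We impose linearity in the states and the Reshetikhin–Turaev relations. A part of a graph next to a gate may be removed by applying the corresponding morphism to the state. The product $ab$ is obtained by stacking $a$ above $b$.

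The action on states makes $A$ a module algebra over $\mathbf U=U^{\otimes\mathbb B}$. In particular, $A$ is graded by $\mathbf X=X^{\mathbb B}$. At $q=1$ we recover $\mathcal O(Y_{\Sigma_n})$ with the Fock–Rosly bracket [BBJ].

When two adjacent ends exchange heights, the state changes by $c$ or by $c^{-1}$, according to the side from which the descending strand reaches the gate. We call *right* the side that gives $c$.

A *spine* is an embedded graph with vertices $x_E$ such that each complementary region is either a disk with one marked point, or a punctured disk bounded by one loop. Color each edge by a simple module. At each gate, attach the half-edges from top to bottom in their order from left to right. Let $V_h$ be the color at the half-edge $h$, so that the two halves of an edge have dual colors. Then
$$A=\bigoplus_{\boldsymbol\lambda\in X_+^{\rm edges}}A_{\boldsymbol\lambda},\qquad A_{\boldsymbol\lambda}=\bigotimes_hV_h. \tag{3.1}$$
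This is the standard presentation [BBJ, BFR], obtained by cutting along the rectangles dual to the edges. To multiply $a$ and $b$, one moves $a_{h'}$ past $b_h$ using $c$ whenever $h$ is to the left of $h'$ at the same gate. One then decomposes the tensor product of the two colors on each edge.

We use a spine of $\Sigma$, with $n$ loops around the punctures added at the far left of one gate $E_0$. Let $L$ be the algebra of the once-punctured disk with one marked point, and put $A_0=\mathcal O_q(Y_\Sigma)$. Then $A=L^{\otimes n}\otimes A_0$ as a vector space, with $u\otimes a=ua$. By a *slot* we mean a factor $L$ or a half-edge of the spine of $\Sigma$.

### 3.2. Corner Wilson lines

We now apply Section 2 to the group $G^{\mathbb B}$, whose Weyl group is $\mathbf W=W^{\mathbb B}$. The symbols $R$, $I_w$, $U_i$ and $\Theta$ refer to this group.

The *corner arc* of a gate $E$ leaves it on the right, follows the boundary past one marked point, and reaches the next gate $E'$ on the left. Define an isometry $\sigma$ of $\mathbf X$ by $(\sigma\lambda)_{E'}=\lambda_E$.

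For $\lambda\in\mathbf X_+$, color the corner arc of $E$ by $V(\lambda_E)$. At each gate, attach the left end above the right end. The resulting element of $A$ with state $f\otimes x\in V(\sigma\lambda)^*\otimes V(\lambda)$ is denoted by $\Phi(f\otimes x)$. Let $f_\lambda$ be a lowest weight vector of $V(\sigma\lambda)^*$, and put
$$\varphi(x)=\Phi(f_\lambda\otimes x),\qquad d_{w,\lambda}=\varphi(\xi_{w\lambda}).$$
At $q=1$, these are matrix coefficients and generalized minors of the corner Wilson lines of [IOS].

**Lemma 3.1.** *For a suitable normalization of the $f_\lambda$, the following hold for homogeneous $x\in V(\lambda)$, $y\in V(\mu)$ and $a\in A$.*

1. *The map $\varphi$ commutes with the $F_s$, and $|\varphi(x)|=|x|-\sigma\lambda$.*
2. $\varphi(x)\,a=\sum_jq^{-(|x|,|a|)-(\sigma\lambda,|\Theta_j^-a|)}\,(\Theta_j^-a)\,\varphi(\Theta_j^+x)$.
3. $\varphi(x)\varphi(y)=q^{(|x|,\sigma\mu)}\varphi(xy)$.
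4. $1\in\varphi(V(\lambda))A$.

*Proof.* Part (1) holds because $f_\lambda$ is killed by the $F_s$.

For (2), push the corner arcs into a collar of the boundary and lower them past $a$. Only the ends interact with $a$. The right ends pass first, by $c$. The left ends then pass by $c^{-1}$, which gives only a power of $q$ because $f_\lambda$ is a lowest weight vector.

For (3), moving $x$ below $f_\mu$ gives the factor $q^{(|x|,\sigma\mu)}$. We are left with parallel strands colored by $V(\lambda)\otimes V(\mu)$. The state $f_\lambda\otimes f_\mu$ selects the component $V(\lambda+\mu)$. One crossing of these two vectors contributes a factor $q^{\pm(\lambda,\mu)}$, which is removed by rescaling $f_\lambda$ by a power $q^{\mp(\lambda,\lambda)/2}$.

For (4), stack the corner arcs above their mirror image, and sum over dual bases at the right ends. This joins the right ends in pairs. The resulting strands retract into the gates at their left ends, and give a nonzero scalar for a suitable state. ∎

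The lemma holds for $L$ as well.

### 3.3. Leading terms

**Proposition 3.2.**

1. *The algebra $A$ is a domain, and $A\otimes C$ is noetherian for every noetherian algebra $C$. The same holds for $L$.*
2. *All $d_{v,\lambda}$ are nonzero.*
3. *Let $n=0$ and $v\in\mathbf W$. There are functions $D:A\setminus\{0\}\to\mathbb Z$, invariant under scalars and satisfying $D(ab)=D(a)+D(b)$, such that the linear forms $\lambda\mapsto D(d_{v,\lambda})$ span $\operatorname{Hom}(\mathbf X,\mathbb Z)$.*

*Proof.* Choose an additive total order on $X$ in which the positive roots are positive. The degree of a tensor product of weight vectors in (3.1) consists of $\boldsymbol\lambda$ and the weights at all half-edges. Compare degrees first by the total height of $\boldsymbol\lambda$, and then lexicographically, listing the half-edges at each gate from left to right. The degrees that occur are well ordered. Let $\ell(a)$ be the top component of $a$, regarded as an element of the domain $\mathcal R=\bigotimes_hR_G$.

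In a product, each nontrivial term of $\Theta$ lowers the weight at one half-edge and raises it at a half-edge further right. Each component other than the highest on an edge lowers $\boldsymbol\lambda$. Hence
$$\ell(ab)\in\mathbb C^\times\,\ell(a)\ell(b),$$
and $A$ is a domain.

Moreover, $\operatorname{gr}A$ is the degree zero part of a cocycle twist of $\mathcal R$, for the grading that compares the colors of the two halves of each edge. This twist is generated by weight vectors of the fundamental modules, with the triangular relations (2.2). By the proof of [BG02, Proposition I.8.17], it has a filtration whose graded ring is a quotient of a quantum affine space. So it remains noetherian after tensoring with $C$. This property passes to the degree zero part and then to $A\otimes C$, proving (1).

Each corner arc follows the boundary of one region of the spine. Give punctured regions the trivial color. Then each edge carries two strands, and the state of $\varphi(x)$ at a gate has the form $f\otimes\omega\otimes\dots\otimes\omega\otimes x$. Here one invariant vector $\omega\in V\otimes V^*$ sits between any two consecutive half-edges. In the top term, each $\omega$ contributes (highest)$\otimes$(lowest). Up to a nonzero scalar, therefore,
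$$\ell(d_{v,\lambda})=\bigotimes_hy_hy_h' .$$
Here $y_h$ is the lowest weight vector in the dual of the color to the left of $h$. The vector $y'_h$ is extremal in the color to the right of $h$, and it is highest unless $h$ is last at its gate. This proves (2).

For (3), take the coordinates of the colors of $\ell(a)$, and the largest power of $F_s$ at a half-edge $h$ that does not kill $\ell(a)$. These functions are additive because $\mathcal R$ is a domain. If a corner arc passes between $h$ and the next half-edge, the functions of the second kind give all coordinates of its color.

Otherwise, the arc runs along a single edge. The arc on the other side of that edge is then of the first type, since otherwise $\Sigma$ would be a bigon. The color of the edge is the sum of one of these two colors and the dual of the other, so it gives the remaining coordinates. ∎

### 3.4. Graded ideals on the open stratum

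**Proposition 3.3.** *Let $I\subset A$ be a graded ideal such that $a\,d_{e,\lambda}\in I$ implies $a\in I$. Then $I=\mathfrak a\otimes A_0$, where $\mathfrak a$ is an ideal of the ordinary tensor product $L^{\otimes n}$ that is stable under $U$ on each factor. In particular, for $n=0$ we have $I=0$ or $I=A$.*

*For $q=1$, the Hamiltonian vector fields and $\operatorname{Lie}\mathbf H$ span the tangent space of $Y_\Sigma$ at every point where $d_{e,\rho}\neq0$.*

*Proof.* Take $x=F_s\xi_\rho$ in Lemma 3.1(2). For homogeneous $a$ we obtain
$$\varphi(F_s\xi_\rho)\,a-\kappa\,a\,\varphi(F_s\xi_\rho)=\kappa'\,(F_sa)\,d_{e,\rho},\qquad\kappa'\ne0 .$$
So $I$ is stable under every $F_s$. Lowering $\Phi(E_sf_\rho\otimes\xi_\rho)$ past $a$ in the same way shows that $I$ is stable under every $E_s$. Thus $I$ is $\mathbf U$-stable.

Fix a gate $E$ and its first $k$ slots. Let $\alpha$ be an arc that starts on the boundary just left of $E$, crosses these slots close to $E$, and then runs inside a region of the spine to a gate. Let $a\in I$ be in the form (3.1). Add to $a$ a strand that goes once around the boundary of the rectangle $\alpha\times[0,1]$. Attach both ends of this strand to the top of the gate $E$, with arbitrary states. We evaluate the result in two ways.

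First, push the two vertical parts of the strand into the adjacent gates. Each is replaced by an end above and an end below those of $a$, at the cost of acting on the state of $a$ by an $R$-matrix. So the result lies in $A(\mathbf Ua)A\subset I$.

Second, shrink the strand to a small loop around the first $k$ slots. The result is a matrix coefficient of the double braiding, applied to those slots. For states of extremal or next-to-extremal weight, these matrix coefficients give $K_{\pm2\lambda}$ (for one sign), and the products of $E_s$ and $F_s$ with invertible Cartan elements.

Therefore $I$ is stable under $U$ acting on the first $k$ slots, for every $k$ and every gate. Taking differences, it is stable under $U$ acting on each single slot.

The summands $(A_0)_{\boldsymbol\lambda}$ are simple and pairwise non-isomorphic for the action on the half-edges. Hence $I=\bigoplus\mathfrak a_{\boldsymbol\lambda}\otimes(A_0)_{\boldsymbol\lambda}$. Stack the colored spine above its mirror image and sum over all states. The result is an unlink, whose value is nonzero. So $1\in(A_0)_{\boldsymbol\lambda}A_0$, and all $\mathfrak a_{\boldsymbol\lambda}$ equal $\mathfrak a=\mathfrak a_0$. The product on the factors $L$ differs from the ordinary one by braidings, which preserve $\mathfrak a$. So $\mathfrak a$ is an ideal for both products.

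For $q=1$, take the first-order terms of these identities, after inverting $d_{e,\rho}$. They show that the module of vector fields generated by the Hamiltonian fields and $\operatorname{Lie}\mathbf H$ contains $\mathfrak g^{\mathbb B}$. It then contains the action of $\mathfrak g$ on each half-edge. These fields span all tangent spaces of $Y_\Sigma\cong G^{\rm edges}$, which gives both assertions. ∎

## 4. Comparison of quantum and Poisson spectra

### 4.1. The local structure theorem

Let $\mathcal I_w\subset A$ be the ideal generated by $\varphi(I_w)$. Fix $v\in\mathbf W$, and let $U_1$, $U_2$ and $\mathcal N$ be as in Section 2.3. Punctures are allowed in this subsection.

**Proposition 4.1.** *The algebra $A$ embeds in a domain $A_v$ in which the $d_{v,\lambda}$ are invertible and every element has the form $a\,d_{v,\lambda}^{-1}$. Let $N$ be the span of the elements $\varphi(x)d_{v,\lambda}^{-1}$ with $x\in\mathcal N\cap V(\lambda)$. Let $B_v=A^{U_1}[d_{v,\lambda}^{-1}]$.*

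1. *Multiplication is a bijection $N\otimes B_v\to A_v$, and $mb=q^{-(|m|,|b|)}bm$ for homogeneous $m\in N$ and $b\in B_v$. The degrees in $N$ are sums of positive roots, and the degree zero part is $\mathbb C$.*
2. *We have $\mathcal I_wA_v=N_w\otimes B_v$, where $N_w\subset N$ is the ideal spanned by the fractions with $x\in I_w$. For $w=v$ this is the augmentation ideal. Hence $B_v\cong(A/\mathcal I_v)[d_{v,\lambda}^{-1}]$.*
3. *For every graded ideal $\mathfrak b\subset B_v$, the ideal $A\cap(N\otimes\mathfrak b)$ satisfies the hypothesis of Proposition 3.3.*

*Proof.* By Lemmas 2.2(2) and 3.1(2),
$$\varphi(x)\,b=q^{-(|x|+\sigma\lambda,\,|b|)}\,b\,\varphi(x)\qquad(x\in\mathcal N\cap V(\lambda),\ b\in A^{U_1}). \tag{4.1}$$
So $\varphi(\mathcal N)A^{U_1}$ is a subalgebra. The $d_{v,\lambda}$ lie in both factors and are therefore normal in it. Let $A_v$ be its localization at these elements.

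Now run the induction of Lemma 2.3 in $A$, with $U_1$ and $U_2$ exchanged. At each step we replace $a$ by $a\,d_{v,\lambda}-\sum\kappa_i\varphi(x_i)(u_ia)$, where $u_i\in U_1$ and $x_i\in\mathcal N$. This shows that every $a\in A$ satisfies $a\,d_{v,\lambda}\in\varphi(\mathcal N)A^{U_1}$ for some $\lambda$. The rule $a\mapsto(a\,d_{v,\lambda})d_{v,\lambda}^{-1}$ then embeds $A$ in $A_v$.

Suppose that $\sum\varphi(x_i)b_i=0$, with linearly independent weight vectors $x_i\in\mathcal N\cap V(\lambda)$ and nonzero $b_i\in A^{U_1}$. Choose $x_i$ whose weight is farthest from $v\lambda$ in height. By Lemma 2.2(3), some weight vector $u\in U_1$ sends it to $\xi_{v\lambda}$ and kills the other $x_j$. Applying $u$ gives $d_{v,\lambda}b_i=0$, contrary to Proposition 3.2. So multiplication is bijective. The relation in (1) follows from (4.1), and the statement on degrees follows from Lemma 2.2(3).

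For (2), Lemma 2.3 shows that each $x\in I_w$ satisfies $x\xi_{v\lambda}\in R^{U_1}(I_w\cap\mathcal N)$ for some $\lambda$. Also $\varphi(R^{U_1})\subset A^{U_1}$. This gives the first assertion. Every weight vector of weight greater than $v\lambda$ lies in $I_v(\lambda)$, which gives the second.

For (3), note that $\xi_\lambda\in\mathcal N$. So $d_{e,\lambda}=m\,d_{v,\lambda}$ with $0\neq m\in N$. This element is not a zero divisor in $N\otimes(B_v/\mathfrak b)$, because $N$ is a domain.

For $q=1$ we also need $A^{U_1}$ to be closed under the bracket. Let $\mathfrak n_1$ be the span of the root vectors of weights $-\beta$ with $\beta\in\Phi_v$. If a sum of two positive roots lies in $\Phi_v$, then so does one of the summands. So the cobracket maps $\mathfrak n_1$ into $\mathfrak n_1\wedge\mathfrak g^{\mathbb B}$, as required. ∎

### 4.2. The strata

Let $C$ be a noetherian algebra, placed in degree zero. For $q=1$ we take $C=\mathbb C$.

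**Lemma 4.2.** *For each prime $P$ of $A\otimes C$, there is a unique $v\in\mathbf W$ such that $P$ contains $\mathcal I_v$ and none of the $d_{v,\lambda}$. We call $v$ the type of $P$. If $P\subset Q$, then the type of $P$ is at most that of $Q$.*

*Proof.* Let $J(\lambda)$ be the largest $\mathbf U^+$-stable graded subspace of $V(\lambda)$ that $\varphi$ maps into $P$. It is proper by Lemma 3.1(4).

Let $x\in V(\lambda)$ be a weight vector that is nonzero and $\mathbf U^+$-invariant modulo $J(\lambda)$. Then $\varphi(x)\notin P$ by maximality. By Lemma 3.1(2), it satisfies (4.1) modulo $P$ for all homogeneous $b\in A$. Thus it is a normal element of a prime ring, and so it is not a zero divisor modulo $P$.

Let $y\in V(\mu)$ be another such vector. Comparing the two commutation relations between $\varphi(x)$ and $\varphi(y)$ gives $(|x|,|y|)=(\lambda,\mu)$. Taking $x=y$ and $\lambda=\rho$ gives $|x|=v\rho$ for some $v$. For arbitrary $y$, the equation $(v\rho,|y|)=(\rho,\mu)$ then forces $|y|=v\mu$.

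So the invariants of $V(\mu)/J(\mu)$ are spanned by $\xi_{v\mu}$. This means that $J(\mu)=I_v(\mu)$, and all the assertions follow. ∎

For the rest of Section 4, let $n=0$. In $B_v$ we extend the definition of $d_{v,\gamma}$ to all $\gamma\in\mathbf X$ by the rule
$$d_{v,\gamma}d_{v,\gamma'}=q^{(v\gamma,\sigma\gamma')}d_{v,\gamma+\gamma'}, \tag{4.2}$$
which holds for dominant weights by Lemma 3.1(3). Put
$$\Lambda_v=\{\gamma\in\mathbf X\mid v\gamma=-\sigma\gamma\},\qquad z_\gamma=q^{-(\gamma,\gamma)/2}d_{v,\gamma}\quad(\gamma\in\Lambda_v).$$
By (4.1), $z_\gamma$ is central in $B_v$. It has degree $2v\gamma$, and $z_\gamma z_{\gamma'}=z_{\gamma+\gamma'}$. So these elements span a copy of the group algebra $\mathbb C[\Lambda_v]$.

**Proposition 4.3.** *The algebra $B_v$ has no graded ideals other than $0$ and $B_v$. Its center is $\mathbb C[\Lambda_v]$. Extension and contraction are inverse bijections between the ideals of $\mathbb C[\Lambda_v]\otimes C$ and those of $B_v\otimes C$.*

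*Proof.* The first assertion follows from Propositions 4.1(3) and 3.3. So every nonzero homogeneous element of the center $Z$ is invertible. The degree zero part of $Z$ is a field of countable dimension over $\mathbb C$, and hence equals $\mathbb C$.

Let $0\neq z\in Z$ have degree $\delta$. Since $z$ commutes with the $d_{v,\lambda}$, we have $(v\lambda+\sigma\lambda,\delta)=0$ for all $\lambda$. This says that $\gamma=v^{-1}\delta$ lies in $\Lambda_v$. Both $z^2$ and $z_\gamma$ are central of degree $2\delta$, so they are proportional.

The functions $D$ of Proposition 3.2(3) extend additively to the nonzero elements of $A_v$. They satisfy $D(d_{v,\gamma})=2D(z)$, so $\gamma\in2\mathbf X$. Now $z$ and $z_{\gamma/2}$ have the same degree and are proportional. Thus $Z=\mathbb C[\Lambda_v]$.

Choose a homogeneous basis $(b_j)$ of $B_v$ over $Z$. Consider the algebra of operators generated by left and right multiplications, together with the Hamiltonian derivations when $q=1$. Over it, $B_v$ is a graded simple module with endomorphism ring $Z$. By the graded density theorem, one of these operators sends a given $b_j$ to $1$ and kills any finite set of the other basis elements. So if $\sum k_jb_j$ lies in an ideal, with $k_j\in Z\otimes C$, then every $k_j$ lies in that ideal. The last assertion follows. ∎

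The bijection respects products, and hence primes. By noetherian localization theory, the primes of $A\otimes C$ of type $v$ are therefore the ideals
$$P(v,\mathfrak p)=\text{the preimage of }\mathfrak pB_v\subset B_v\otimes C,\qquad\mathfrak p\in\operatorname{Spec}(\mathbb C[\Lambda_v]\otimes C).$$

### 4.3. Inclusions between the strata

Fix $w\le v$. Call a positive root $\beta$ *relevant* if $wr_\beta$ covers $w$ in the Bruhat order and $wr_\beta\le v$. Put $N'=N/N_w$, so that $A_v/\mathcal I_wA_v=N'\otimes B_v$.

**Lemma 4.4.** *The image of $d_{w,\lambda}$ in $N'\otimes B_v$ is $m_\lambda d_{v,\lambda}$, where $m_\lambda\in N'$ is normal and not a zero divisor. Let $N''=N'[m_\lambda^{-1}]$, and define $m_\gamma=d_{w,\gamma}d_{v,\gamma}^{-1}\in N''$ for $\gamma\in\mathbf X$.*

1. *The space $N''$ is a direct sum of homogeneous lines, one of which is $\mathbb C\cdot1$. Multiplication by each $m_\gamma$ permutes these lines, and $N'$ is a sum of some of them.*
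2. *We have $m_\gamma\in N'$ if and only if $\langle\beta^\vee,\gamma\rangle\ge0$ for all relevant $\beta$.*
3. *If $m_\gamma$ is a scalar, then $w\gamma=v\gamma$ and $d_{w,\gamma}=d_{v,\gamma}$ in $N''\otimes B_v$.*

*Proof.* The space $N'$ is the direct limit of the components of $\mathcal N/(I_w\cap\mathcal N)$ along multiplication by the $\xi_{v\mu}$. Its product agrees with that of $R$, up to nonzero scalars on homogeneous elements. By Lemma 2.3, $\xi_{w\lambda}\xi_{v\mu}\in\mathcal N+I_w$ for large $\mu$, which gives $m_\lambda$. Its stated properties follow from those of $\xi_{w\lambda}$ modulo $I_w$.

(1) By Lemma 2.2(3), we have $\mathcal N\cap I_v^-=0$ and $V(\mu)^{U_1}\subset\mathbb C\xi_{v\mu}+I_v^-$. Apply Lemma 2.3 with $J=R$ and with $J=I_w$. After multiplication by some $\xi_{v\mu}$, every element of $R$ is congruent modulo $I_v^-$ to an element of $\mathcal N$. Likewise, every element of $I_w$ becomes congruent to an element of $I_w\cap\mathcal N$.

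Hence $N'$ is also the direct limit of the components of $R/(I_w+I_v^-)$. By Proposition 2.1, the elements of $\mathbf B$ that survive in this limit decompose $N'$ into lines. Multiplication by $m_\lambda$ sends each line to a line or to zero, and it is injective. Inverting the $m_\lambda$ gives (1).

(2) By Proposition 2.1, the lines and the action of the $m_\gamma$ on them are independent of $q$. So we may take $q=1$. Then $R/I_w$ is the multi-homogeneous coordinate ring of the Schubert variety $X^w$ of codimension $l(w)$. By Lemma 2.3, $N'$ is the ring of $U_2$-invariant functions on its affine open subset where $\xi_{v\rho}\ne0$. This subset meets $X^u$ exactly when $w\le u\le v$.

The element $m_\gamma$ is the invariant rational function $\xi_{w\gamma}/\xi_{v\gamma}$. By Chevalley's formula, its divisor on this open subset is $\sum\langle\beta^\vee,\gamma\rangle X^{wr_\beta}$, summed over the relevant $\beta$. Since Schubert varieties are normal, (2) follows. See [Bri] for both facts.

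(3) The degree of $m_\gamma$ is $w\gamma-v\gamma$, which gives the first claim. Write $\gamma=\lambda-\mu$ with $\lambda,\mu$ dominant. For large $\nu$, the elements $\xi_{v\nu}\xi_{w\lambda}$ and $\xi_{v(\nu+\gamma)}\xi_{w\mu}$ are proportional modulo $I_w$. By Proposition 2.1(2) both are basis elements modulo $I_w$, so they are equal. Applying $\varphi$ gives
$$q^{-(v\nu,\sigma\lambda)}d_{v,\nu}d_{w,\lambda}=q^{-(v\nu+v\gamma,\sigma\mu)}d_{v,\nu+\gamma}d_{w,\mu}.$$
By (4.2) and $w\gamma=v\gamma$, this reduces to $d_{v,\nu}d_{w,\gamma}d_{w,\mu}=d_{v,\nu}d_{v,\gamma}d_{w,\mu}$. ∎

Define a monoid and a linear map by
$$\Lambda_{w,v}=\{\gamma\in\Lambda_w\mid\langle\beta^\vee,\gamma\rangle\ge0\text{ for all relevant }\beta\},$$
$$\varepsilon:\mathbb C[\Lambda_{w,v}]\to\mathbb C[\Lambda_v],\qquad\varepsilon(z_\gamma)=\begin{cases}z_\gamma&\text{if }w\gamma=v\gamma,\\0&\text{otherwise.}\end{cases}$$
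We extend $\varepsilon$ by the identity of $C$.

**Theorem 4.5.** *Let $q$ be either not a root of unity or equal to $1$. The prime ideals of $\mathcal O_q(Y_\Sigma)\otimes C$ are the distinct ideals $P(w,\mathfrak p)$, where $w\in\mathbf W$ and $\mathfrak p\in\operatorname{Spec}(\mathbb C[\Lambda_w]\otimes C)$. Moreover,*
$$P(w,\mathfrak p)\subset P(v,\mathfrak q)\iff w\le v\ \text{ and }\ \varepsilon\big(\mathfrak p\cap(\mathbb C[\Lambda_{w,v}]\otimes C)\big)\subset\mathfrak q .$$

*Proof.* Only the criterion remains to be proved, and by Lemma 4.2 we may assume $w\le v$. We suppress the factor $C$, which is carried along unchanged.

The map $A\to N''\otimes B_v$ kills $\mathcal I_w$ and inverts the $d_{w,\lambda}$. So it induces a map $\iota:B_w\to N''\otimes B_v$. This map is injective by Proposition 4.3, and it sends $\mathbb C[\Lambda_w]$ into the center.

The map $A\to B_v$ is the composite of $A\to N'\otimes B_v$ with the augmentation $\pi:N'\otimes B_v\to B_v$. The map $\pi$ kills every line of Lemma 4.4 except $\mathbb C\cdot1$. By that lemma, $\iota(z_\gamma)$ lies in $N'\otimes B_v$ exactly when $\gamma\in\Lambda_{w,v}$, and then $\pi\iota(z_\gamma)=\varepsilon(z_\gamma)$.

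Suppose that $P(w,\mathfrak p)\subset P(v,\mathfrak q)$, and let $k\in\mathfrak p\cap\mathbb C[\Lambda_{w,v}]$. For some $\lambda$, the element $\iota(k)d_{v,\lambda}$ is the image of some $a\in A$. Since $\iota$ is injective, the image of $a$ in $B_w$ lies in $kB_w$. So $a\in P(w,\mathfrak p)\subset P(v,\mathfrak q)$. Applying $\pi$ gives $\varepsilon(k)d_{v,\lambda}\in\mathfrak qB_v$, and hence $\varepsilon(k)\in\mathfrak q$.

For the converse, let $N^\circ$ be the sum of the lines $\mathbb Cm_\gamma$ with $\gamma\in\Lambda_w$. Let $N^\perp$ be the sum of all other lines. The decomposition
$$N''\otimes B_v=(N^\circ\otimes B_v)\oplus(N^\perp\otimes B_v)$$
is stable under $\mathbb C[\Lambda_w]$ and restricts to a decomposition of $N'\otimes B_v$.

Let $\Lambda^\circ\subset\Lambda_w$ be the subgroup of those $\gamma$ for which $m_\gamma$ is a scalar. Choose a homogeneous basis $(b_j)$ of $B_v$ over its central subalgebra $\mathbb C[\Lambda^\circ]$. Distinct cosets of $\Lambda^\circ$ give distinct lines. Hence
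$$N^\circ\otimes B_v=\bigoplus_j\iota(\mathbb C[\Lambda_w])\,b_j,\qquad(N^\circ\cap N')\otimes B_v=\bigoplus_j\iota(\mathbb C[\Lambda_{w,v}])\,b_j .$$

Let $a\in P(w,\mathfrak p)$. Its image lies both in $N'\otimes B_v$ and in the ideal generated by $\iota(\mathfrak p)$. Its component in $N^\circ\otimes B_v$ is therefore $\sum\iota(k_j)b_j$, with $k_j\in\mathfrak p\cap\mathbb C[\Lambda_{w,v}]$. The other component is killed by $\pi$. So the image of $a$ in $B_v$ is $\sum\varepsilon(k_j)b_j$. If the stated condition holds, this lies in $\mathfrak qB_v$, and so $a\in P(v,\mathfrak q)$. ∎

### 4.4. Proof of Theorem 1

The partially ordered set described by Theorem 4.5, with $C=\mathbb C$, does not involve $q$. Neither does the action of $\mathbf H$, since $z_\gamma$ has degree $2v\gamma$. In both spectra, every closed set is a finite union of closures of points. So the resulting equivariant order isomorphism is a homeomorphism.

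For a noetherian $\mathbb C$-algebra of countable dimension, locally closed primes are primitive. For a primitive ideal, the Goldie quotient ring of the quotient algebra has center $\mathbb C$ [BG02, II.7]. Thus if $P(v,\mathfrak p)$ is primitive, then $\mathfrak p$ is maximal. Conversely, if $\mathfrak p$ is maximal, every larger prime has type greater than $v$ and so contains $d_{v,\rho}$. Then $P(v,\mathfrak p)$ is locally closed, and hence primitive.

It remains to show that for $q=1$ the ideals $P(v,\mathfrak m)$, with $\mathfrak m$ maximal, are the ideals of the symplectic leaves. The stratum $Y^v=\operatorname{Spec}B_v$ is the locus where the corner Wilson lines lie in the Bruhat cell $B^-v^{-1}B^+$ of $G^{\mathbb B}$. These strata partition $Y_\Sigma$, and each is a union of leaves.

By Proposition 4.1, the open set $\{d_{v,\rho}\ne0\}$ is $\operatorname{Spec}N\times Y^v$, so $Y^v$ is smooth. Every point of $Y^v$ is the projection of a point where $d_{e,\rho}\ne0$. Under this projection, the Hamiltonian fields of elements of $N$ go to vectors tangent to $\mathbf H$-orbits. By Proposition 3.3, the Hamiltonian fields of $B_v$ and $\operatorname{Lie}\mathbf H$ therefore span every tangent space of $Y^v$.

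By (4.1), the subspace of $\operatorname{Lie}\mathbf H$ spanned by the $v\lambda+\sigma\lambda$ acts by the Hamiltonian fields of the functions $\log d_{v,\lambda}$, up to sign. This subspace has codimension $\operatorname{rank}\Lambda_v$. So the leaves have codimension at most $\operatorname{rank}\Lambda_v$ in $Y^v$.

On the other hand, the leaves lie in the fibers of the map $Y^v\to\operatorname{Spec}\mathbb C[\Lambda_v]$. This is an equivariant map onto an $\mathbf H$-orbit, so its fibers are smooth of codimension $\operatorname{rank}\Lambda_v$. They are irreducible because $\mathfrak mB_v$ is prime. Hence each fiber is a single leaf.

Finally, a union of leaves is Zariski closed exactly when it is the zero set of a Poisson ideal. So the quotient topology on the set of leaves is the one induced from $\operatorname{PSpec}\mathcal O(Y_\Sigma)$. ∎

## 5. Punctured surfaces

In this section $q$ is not a root of unity, and $A_n=\mathcal O_q(Y_{\Sigma_n})$. The symbols $U$ and $\Theta$ again refer to a single copy of $\mathfrak g$.

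The matrix coefficients of the double braiding identify $L$ with the ad-locally finite part of $U$ [Jos, §7.1; VY, Chapter 3]. The element $d_{e,\lambda}$ of $L$ becomes a multiple of $K_{-2\lambda}$. The localization of $L$ at these elements is $U^{\rm ev}$, and $U=\bigoplus_{\nu\in X/2X}U^{\rm ev}K_\nu$.

We regard the first factor $L$ as a subalgebra of $A_n=L\otimes A_{n-1}$. Let $A_{n-1}^\mu$ be the part of $A_{n-1}$ of weight $\mu$ at the gate $E_0$, and put
$$\mathcal D=\bigoplus_\mu U^{\rm ev}K_{-\mu}\otimes A^\mu_{n-1}\ \subset\ U\otimes A_{n-1}.$$

**Lemma 5.1.** *There is an embedding of algebras $\psi:A_n\to\mathcal D$ with*
$$\psi(u)=u\otimes1\quad(u\in L),\qquad\psi(a)=\sum_j\Theta_j^-K_{-\mu}\otimes\Theta_j^+a\quad(a\in A^\mu_{n-1}),$$
*where $\Theta_j^+$ acts at $E_0$. It identifies $\mathcal D$ with the Ore localization of $A_n$ at the elements $K_{-2\lambda}\in L$. For homogeneous $x\in R$,*
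$$\psi(\varphi(x))\in\mathbb C^\times K_\nu\otimes\varphi(x)+U\otimes\varphi(\mathbf U^+_+x)\quad\text{for some }\nu. \tag{5.1}$$

*Proof.* Fill the first puncture with a vertical strand colored by a module $V$. Attach its two ends to the top and the bottom of the gate $E_0$. This defines a homomorphism $A_n\to\operatorname{End}(V)\otimes A_{n-1}$, since the strand can be pushed into the gate at any level between two stacked graphs.

Pushing the whole strand into the gate gives the double braiding on $L$, and the braiding (2.1) on $A_{n-1}$. Since finite-dimensional modules separate the elements of $U$, we obtain $\psi$. Formula (5.1) follows as in Lemma 3.1(2), with the left end contributing only a Cartan element.

If $\Theta_j^-$ has weight $-\beta$, then $\Theta_j^-K_\beta\in U^{\rm ev}$. So $\psi$ takes values in $\mathcal D$. Its formula is unitriangular, so $\mathcal D$ is a free $U^{\rm ev}$-module, on either side, on the image of a homogeneous basis of $A_{n-1}$. Injectivity and the statement on localization follow. ∎

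**Lemma 5.2.** *Each $K_{-2\lambda}\in L$ generates the unit ideal of $A_n$.*

*Proof.* Suppose that it lies in a prime of type $v$. Then its image generates a proper graded ideal $\mathfrak b$ of $B_v$. By Propositions 4.1(3) and 3.3, we have $A_n\cap(N\otimes\mathfrak b)=\mathfrak a\otimes A_0$ for a proper stable ideal $\mathfrak a\subset L^{\otimes n}$. By Proposition 4.1(2),
$$K_{-2\lambda}\,d_{v,\mu}\in\mathfrak a\otimes A_0+\mathcal I_v\quad\text{for some }\mu. \tag{5.2}$$

Since $\mathfrak a$ is ad-stable, $\mathfrak aU^{\otimes n}$ is a two-sided ideal. It is proper. Otherwise $\mathfrak a$ would contain a tensor product of elements $K_{-2\nu}$, and then stability and Lemma 3.1(1),(4), applied to $L$, would give $1\in\mathfrak a$.

Let $B^0_v\neq0$ be the algebra $B_v$ of the unpunctured surface. Iterating $\psi$ gives a homomorphism
$$A_n\to\big(U^{\otimes n}/\mathfrak aU^{\otimes n}\big)\otimes B^0_v$$
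to a nonzero ring. It kills $\mathfrak a\otimes A_0$, because $\mathfrak a$ is stable on each factor. By (5.1), it kills $\mathcal I_v$ and sends $d_{v,\mu}$ to a unit. It also sends $K_{-2\lambda}$ to a unit. This contradicts (5.2). ∎

*Proof of Theorem 2.* We prove by induction on $n$ that, for every noetherian $C$, there is an $\mathbf H$-equivariant order isomorphism
$$\operatorname{Spec}(A_n\otimes C)\cong\operatorname{Spec}\big(A_0\otimes(U^{\rm ev})^{\otimes n}\otimes C\big).$$
All these rings are noetherian, so such an isomorphism is a homeomorphism. By Lemmas 5.1 and 5.2, we have $\operatorname{Spec}(A_n\otimes C)\cong\operatorname{Spec}(\mathcal D\otimes C)$.

The ring $\mathcal E=U\otimes A_{n-1}\otimes C$ has two gradings by $X/2X$. They give $U^{\rm ev}K_\nu\otimes A_{n-1}^\mu\otimes C$ the degrees $\nu$ and $\nu+\mu$, respectively. Their degree zero parts are
$$\mathcal E_0=U^{\rm ev}\otimes A_{n-1}\otimes C,\qquad\mathcal E_1=\mathcal D\otimes C .$$
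In both cases $\mathcal E=\bigoplus_\nu\mathcal E_iK_\nu$. Every ideal of $\mathcal E_i$ is stable under conjugation by the $K_{2\nu}$. It is therefore graded by the weights of $U$, and so it is stable under conjugation by the $K_\nu$.

It follows that the ideals of $\mathcal E_i$ correspond to the graded ideals of $\mathcal E$, compatibly with products. The primes of $\mathcal E_i$ thus correspond to the intersections of the orbits of the finite group $\operatorname{Hom}(X/2X,\pm1)$ in $\operatorname{Spec}\mathcal E$.

The two actions of this group differ by elements of order at most two in $\mathbf H$, acting on $A_{n-1}$. These elements fix each $z_\gamma$, which has degree $2v\gamma$. By Theorem 4.5 and the induction hypothesis for the algebra $U\otimes C$, they fix every prime of $\mathcal E$. So the two sets of orbits coincide, and $\operatorname{Spec}\mathcal E_1\cong\operatorname{Spec}\mathcal E_0$.

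These identifications are equivariant, because the adjoint action of $H$ on $U$ fixes all ideals. The induction hypothesis for $U^{\rm ev}\otimes C$ completes the step.

Now take $C=(U^{\rm ev})^{\otimes n}$ in Theorem 4.5. As in Section 4.4, $P(v,\mathfrak p)$ is locally closed if and only if $\mathfrak p$ is. This means that $\mathfrak p$ is generated by a maximal ideal $\mathfrak m$ of $\mathbb C[\Lambda_v]$ and a locally closed prime $J$ of $C$. For such ideals, the criterion of Theorem 4.5 splits into the criterion for the maximal ideals and the inclusion of the ideals $J$. ∎

**Remark 5.3.** Locally closed primes are always primitive. Suppose that only finitely many primes of $(U^{\rm ev})^{\otimes n}$ have any given central character. Then Theorem 4.5 shows that $A_0\otimes(U^{\rm ev})^{\otimes n}$ satisfies the Dixmier–Moeglin equivalence. By [BWY], this equivalence transfers along homeomorphisms of spectra of noetherian $\mathbb C$-algebras of countable dimension. In that case the primitive ideals of $A_n$ are exactly the pairs in Theorem 2. The finiteness assumption is the quantum form of Duflo's theorem; see [Jos, §8.4] for generic $q$. We do not prove it for every $q$ considered here, and it is used nowhere else.

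## 6. Examples

Throughout this section, $\Sigma$ has no punctures.

### 6.1. The space $\mathcal A^\times_{G,\Sigma}$

On the closed stratum $Y^{w_0}$, each corner Wilson line lies in $w_0B^+$. By the closed embedding theorem of [IOS, Section 3], this stratum is isomorphic to $\mathcal A^\times_{G,\Sigma}$, after untwisting the local systems by a trivialization of $T\Sigma$. The functions $d_{w_0,\gamma}$ become the Laurent monomials in the frozen variables, up to signs. Thus $B_{w_0}$ quantizes the ring studied in [IOS], and Proposition 4.3 gives the following.

**Corollary 6.1.** *The algebra $B_{w_0}$ is a noetherian domain, and each of its two-sided ideals is generated by central elements. Its center is spanned by the frozen monomials $d_{w_0,\gamma}$ with $\sigma\gamma=\gamma^*$.*

### 6.2. Torus-invariant primes

The $\mathbf H$-invariant primes of $\mathcal O_q(Y_\Sigma)$ are the ideals $P(w,0)$. They form a copy of the Bruhat order on $W^{\mathbb B}$. The algebra is primitive if and only if $\Lambda_e=0$. This holds exactly when every boundary component has an odd number of marked points.

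### 6.3. The $SL_2$ case

Write $W=\{e,r\}$. For a surface of any positive genus with one marked point, we have $\Lambda_e=0$ and $\Lambda_r=X$. The primes are $0$, $P(r,0)$, and $P(r,(z_\varpi-t))$ for $t\in\mathbb C^\times$.

For the quadrilateral, $\Lambda_e$ is generated by $\gamma=(\varpi,-\varpi,\varpi,-\varpi)$. Consider the primitive ideal $P_t=P(e,(z_\gamma-t))$ and a type $v\neq e$. If $v$ equals $r$ at both an odd and an even corner, then $\Lambda_{e,v}=0$, and $P_t$ lies in every prime of type $v$. Otherwise, one of $z_{\pm\gamma}$ lies in $\mathbb C[\Lambda_{e,v}]$ and is killed by $\varepsilon$, so $P_t$ lies in no prime of type $v$.
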